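# THE GROTHENDIECK–SERRE CONJECTURE FOR $p$-HENSELIAN REGULAR LOCAL RINGS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a regular local ring of residue characteristic $p$, $G$ a reductive $R$-group scheme and $E$ a $G$-torsor which is trivial over the field of fractions. We prove that the reduction of $E$ modulo $p$ is trivialized by a power of Frobenius. If $p$ is prime to the orders of the Weyl group and of the outer monodromy group of $G$, then $E$ is trivial modulo $p$. Hence the Grothendieck–Serre conjecture holds for these groups whenever $R$ is henselian along $p$, for instance $p$-adically complete. The dimension and the ramification of $R$ are arbitrary, and $G$ may be anisotropic of any type.

## Introduction

Let $(R,\mathfrak m)$ be a regular local ring with field of fractions $K$, and let $G$ be a reductive group scheme over $R$. Grothendieck and Serre conjectured that a $G$-torsor with a $K$-point has an $R$-point. For projective unitary groups over rings containing a field of characteristic $\ne2$, Panin [P1] deduced this from a purity theorem for similarity factors. The conjecture is now known for all $G$ when $R$ contains a field [FP], [P2]. After [Č1] and [ČF], Liu [L] proved it for all unramified $R$. These proofs move the poles of a rational section along a family of curves. For this they need smoothness over a field or a Dedekind ring.

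The remaining case is the ramified one, in which $p=\operatorname{char}R/\mathfrak m$ is a non-zero element of $\mathfrak m^2$. Here the conjecture is known for tori [CTS], in dimension one and for henselian rings [Ni], [Gu1], for quasi-split groups in dimension two [Gu2], for certain classical groups in small dimension [BFP], and for $\mathrm{SO}(q)$ when $p\neq 2$ [T].

We treat groups of all types, in all dimensions and with arbitrary ramification. We show that a rationally trivial torsor is trivial over $R/pR$, apart from finitely many $p$ determined by the type and the outer monodromy of $G$. For absolutely simple exceptional groups, including anisotropic forms of $E_8$, any $p\ge 11$ is allowed. This proves the conjecture for such $G$ when the pair $(R,pR)$ is henselian. An example is the $p$-adic completion of the local ring at the origin of
$$\mathbb Z_{(p)}[x_1,\dots,x_d]/(p-f),\qquad f\in(x_1,\dots,x_d)^2,\quad f\not\equiv0 \bmod p .$$
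For $d\geq 2$ this ring is not henselian. Its reduction modulo $p$ is the Zariski local ring of the hypersurface $f=0$, whose singularity is arbitrary. We do not prove the conjecture for rings that are not henselian along $p$. At the excluded primes we obtain triviality only after a Frobenius pullback.

Resolution of singularities is not used. We show instead that the reduction modulo $p$ of any blow-up of $\operatorname{Spec}R$ is dominated, up to Frobenius, by a tower in which each step is cut out by one linear equation in a $\mathbb P^1$-bundle. We then descend along the tower.

Several ideas are borrowed. The towers come from MacLane's key polynomial expansions [M]; compare Popescu's presentation of valuation rings by complete intersections [Po2]. Regularity enters through Scholze's tilting [Sch], applied to a cover of the kind used in [Č2]. Lemma 4.2 is the argument of [OP] and [FP], run with generic parameters. The scheme of germs in §5 is modelled on Drinfeld's construction [Dr].

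In §1 the Main Theorem is reduced to a statement about Frobenius (Theorem 1.2). The Domination Lemma is stated in §2 and proved in §3. Section 4 contains three lemmas on torsors, and §5 the Descent Lemma. Theorem 1.2 is proved for rings essentially of finite type in §6 and in general in §7.

## §1. Rationally trivial torsors are trivial modulo $p$

Let $R$ be a regular local ring of residue characteristic $p>0$, $K$ its field of fractions and $G$ a reductive $R$-group scheme. Let $G_0$ be the split form of $G$ and $W$ its Weyl group. Since $R$ is normal, $\pi_1(R)$ acts on the based root datum through a finite group $\Gamma$. We call $G$ *tame* if $p\nmid|W|\cdot|\Gamma|$. Inner forms of a tame group are tame.

**1.1. Theorem (Main).** *Let $G$ be tame. Every $G$-torsor over $R$ which is trivial over $K$ is trivial over $R/pR$. If the pair $(R,pR)$ is henselian, then the map $H^1(R,G)\to H^1(K,G)$ is injective.*

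We deduce this from a theorem valid for all $G$ and $p$. Write $\mathrm{Fr}$ for the absolute Frobenius.

**1.2. Theorem (Frobenius Theorem).** *Let $G$ be any reductive $R$-group scheme and $E$ a $G$-torsor which is trivial over $K$. Then $(\mathrm{Fr}^n)^*(E_{R/pR})$ is trivial for some $n$.*

### Reduction to the Frobenius Theorem

The group $H=G_0\rtimes(G_0^{\rm ad}\rtimes\Gamma)$ acts on $G_0$ by translations and automorphisms. The pair $(G,E)$ comes from an $H$-torsor $\xi$, and $E=\xi\times^HG_0$. Put $A=R/pR$. We show that $(\mathrm{Fr}^k)^*\xi_A\simeq\xi_A$ for some $k>0$. (For a closely related statement see [CGR].)

Let $\mathbf T$ be a split maximal torus of $H^0$ and $N$ its normalizer in $H$. The constant group $N/\mathbf T$ has order $m=|W|^2|\Gamma|$, which is prime to $p$. Reductive groups over local rings have maximal tori [SGA3, XIV, 3.20], so $\xi_A$ comes from an $N$-torsor $\eta$. The quotient $\bar\eta=\eta/\mathbf T$ is finite étale, whence $\mathrm{Fr}^*\bar\eta=\bar\eta$ canonically.

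The isomorphism classes of liftings of $\bar\eta$ to $N$ form a torsor under $H^1(A,\mathbf T')$, where $\mathbf T'$ is the twist of $\mathbf T$ by $\bar\eta$. This group is killed by $m$, because $\mathbf T'$ splits over the semilocal scheme $\bar\eta$. Frobenius acts on it as multiplication by $p$. So if $\mathrm{Fr}^*\eta=\eta+\delta$, then
$$(\mathrm{Fr}^k)^*\eta=\eta+(1+p+\dots+p^{k-1})\delta .$$
The coefficient is divisible by $m$ for a suitable $k>0$, as required.

It follows that $E_A\simeq(\mathrm{Fr}^{kj})^*E_A$ as $A$-schemes for every $j$. By Theorem 1.2, $E(A)\ne\emptyset$. If $(R,pR)$ is henselian, a point of $E(A)$ lifts to $R$, since $E$ is smooth and affine. Injectivity follows by twisting. ∎

**1.3. Corollary.** *If $(R,pR)$ is henselian, two tame reductive $R$-group schemes which are isomorphic over $K$ are isomorphic over $R$.*

*Proof.* The induced isomorphism of based root data extends over the normal ring $R$. Its liftings form a rationally trivial torsor under a tame adjoint group. ∎

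## §2. A Domination Lemma

All schemes in §§2–5 are noetherian. We write $\mathbb P(V)=\operatorname{Proj}\operatorname{Sym}V$.

**2.1. Definition.** Let $V$ be a vector bundle of rank two on a reduced scheme $T$, and let $\ell\in H^0(T,V)$. The reduced zero scheme $T'\subset\mathbb P(V)$ of the linear form $\ell$ is called a *step* over $T$. Its geometric fibres, with their reduced structure, are points or projective lines. A *tower* over a scheme $Z$ is a finite sequence of steps starting from $Z_{\rm red}$. A morphism $Y\to Z$ is *dominated by a tower* if the top of some tower over $Z$ has a $Z$-morphism to $Y$.

No regularity is required of $\ell$. So the reduced pullback of a tower is a tower, and morphisms dominated by towers are stable under base change and composition.

Let $\pi$ be a global function on a scheme, and assume it is not a zero divisor. A coherent ideal is *admissible* if it contains a power of $\pi$. Its blow-up is then also called admissible.

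**2.2. Theorem (Domination Lemma).** *Let $Z$ be a scheme with an ample line bundle and a non-zero-divisor $\pi\in\mathcal O(Z)$. Let $V$ be a vector bundle of rank two on $Z$, and let $P'\to P=\mathbb P(V)$ be an admissible blow-up. Then there is an admissible blow-up $Z^+\to Z$ such that $P'\times_ZZ^+\to P\times_ZZ^+$ is dominated by a tower.*

The proof is given in §3. We draw two consequences first.

**2.3. Corollary.** *Let $X$ be a smooth irreducible affine variety over a field and $I\neq0$ an ideal. Then $\mathrm{Bl}_IX\to X$ is dominated by a tower.*

*Proof.* First let $X=\mathbb A^n$, and use induction on $n$. Extend $I$ to $\mathbb P^1\times\mathbb A^{n-1}$ and divide it by its divisorial part. Its zero set then does not dominate $\mathbb A^{n-1}$. So $I$ is admissible for some non-zero function $\pi$ on $Z=\mathbb A^{n-1}$. Apply Theorem 2.2, and apply the induction hypothesis to $Z^+\to Z$.

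In general embed $X$ in $\mathbb A^n$. By smoothness there is a connected étale neighbourhood $U\to\mathbb A^n$ of $X$ with a retraction $r:U\to X$. Let $U'$ be the blow-up of $r^*I$. By [RG] there is a blow-up $B\to\mathbb A^n$ over which the strict transform of $U'$ is flat. This strict transform is flat, proper and birational over $U\times_{\mathbb A^n}B$, so the two coincide. We obtain morphisms
$$X\times_{\mathbb A^n}B\to U'\to\mathrm{Bl}_IX,$$
whose composite is an $X$-morphism. Now apply the first case to $B$. ∎

**2.4. Corollary.** *Let $X$ be a reduced flat quasi-projective $\mathbb Z_{(p)}$-scheme and $Y\to X$ a projective morphism. Suppose that $Y_{\mathbb Q}\to X_{\mathbb Q}$ is dominated by a tower. Then there is a $p$-admissible blow-up $X^+\to X$ such that $Y\times_XX^+_{\mathbb F_p}\to X^+_{\mathbb F_p}$ is dominated by a tower.*

*Proof.* Use induction on the number of steps. If there are none, the section over $X_{\mathbb Q}$ extends to an admissible blow-up.

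Otherwise let $T_1\to X_{\mathbb Q}$ be the first step, given by $(V,\ell)$. Apply the induction hypothesis to a projective $X$-scheme, flat over $\mathbb Z_{(p)}$, with generic fibre $T_1$. This reduces us to the case $Y_{\mathbb Q}=T_1$.

After an admissible blow-up of $X$ and a rescaling of $\ell$, both $V$ and $\ell$ extend to $X$. Choose an admissible blow-up $P^+$ of $\mathbb P(V)$ such that the closure $Y'$ of $T_1$ in $P^+$ maps to $Y$. The ideal $J$ of $Y'$ satisfies $p^cJ^k\subset(\ell)$ for some $c$ and $k$.

After a further admissible blow-up of $X$, the lattice $V'=V+\mathcal O\cdot\ell'$ is locally free, where $\ell'=\ell/p^c$. Let $P'$ be an admissible blow-up of $\mathbb P(V')$ which maps to $P^+$. By Theorem 2.2, after replacing $X$ by an admissible blow-up $X^+$, the map $P'\to\mathbb P(V')$ is dominated by a tower. Restrict this tower to the step $\{\ell'=0\}$ over $X^+_{\mathbb F_p}$.

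It remains to see that the top of the restricted tower maps set-theoretically into $Y'$. Consider a point of $P'$ at which $p$ and $\ell'$ vanish. It is the centre of a valuation with $0<|p|<1$. For this valuation $|\ell'|<1$ in the norm defined by $V'$. Hence the norms defined by $V$ and $V'$ agree, and $|\ell|<|p|^c$. So all sections of $J$ have absolute value $<1$, and the centre in $P^+$ lies in $Y'$. ∎

## §3. Proof of the Domination Lemma

Let $\Omega$ denote a complete algebraically closed field with a real-valued absolute value, and $\Omega^\circ$ its ring of integers. By an *$\Omega$-point* of a $Z$-scheme we mean an $\Omega^\circ$-point with $0<|\pi|<1$. Every point of $\{\pi=0\}$ on a scheme without $\pi$-torsion is the centre of an $\Omega$-point, and the residue field of $\Omega$ can be taken as large as we like. At an $\Omega$-point, $|I|$ denotes the largest absolute value of a section of an ideal $I$.

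### 3.1. Forms and their expansions

A *form of degree $n$* is a global section $\varphi$ of $\mathcal O_P(n)\otimes L$, where $L$ is a line bundle on $Z$. We always mark $\varphi$ with an integer $c_\varphi>0$, and we put $e_\varphi=(\varphi,\pi^{c_\varphi})\subset\mathcal O_P$.

For a finite set $\Phi$ of marked forms, let $\mathcal I(\Phi)$ be the set of ideals obtained by sums and products from the $e_\varphi$, $\varphi\in\Phi$, and the pullbacks of admissible ideals of $Z$. Every admissible ideal of $P$ belongs to some $\mathcal I(\Phi)$. If all forms in $\Phi$ have degree zero, the blow-up of an ideal in $\mathcal I(\Phi)$ is of the shape $P\times_ZZ^+$.

Fix finitely many pairs $(T_0,T_1)$ of linear forms with the following property. For each point $z\in P$, one of the pairs is a basis of a twist of $V$ near the image of $z$ in $Z$, and has $T_0(z)\neq0$.

Let $\varphi,Q$ be forms with $\deg\varphi\ge\deg Q=d\ge1$. Take one of the pairs, an integer $1\le j\le d+1$, and put $\lambda=T_0+\pi^jT_1$. Where the resultant $\operatorname{Res}(\lambda,Q)$ and $T_0\wedge T_1$ are invertible on $Z$, we can expand $\varphi$ in powers of $Q$ by Euclidean division. Clearing denominators gives an identity of forms
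$$\rho\,\varphi=\sum_{k\geq 0} f_k\,\lambda^{a_k}Q^k,\qquad \deg f_k<d,\quad a_k\geq 0, \tag{1}$$
where $\rho$ is a power of $(T_0\wedge T_1)\operatorname{Res}(\lambda,Q)$ and has degree zero.

By Lagrange interpolation at the nodes $\pi^j$ there is an integer $b>0$ with the following property.

$(*)$ At any $\Omega$-point where $(T_0,T_1)$ is a basis and some coefficient of $Q$ has absolute value $\geq|\pi|^{c_Q}$, one has $|\rho|\ge|\pi|^b$ for at least one $j$.

Mark $\rho$ and the $f_k$ with the integer $b+c_\varphi+1$. Call $\Phi$ *closed* if, for all such $\varphi,Q\in\Phi$, it contains the $f_k$ of each of the finitely many expansions (1). Since $\deg f_k<\deg Q$, every finite set is contained in a finite closed set: treat the forms $Q$ in order of decreasing degree. Removing a form of maximal degree from a closed set leaves it closed. Hence Theorem 2.2 follows by induction from the next proposition.

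**3.2. Proposition.** *Let $\Phi=\Psi\cup\{\varphi\}$ be closed, where $\varphi$ has maximal and positive degree. For each $J\in\mathcal I(\Phi)$ there is $I\in\mathcal I(\Psi)$ such that $\mathrm{Bl}_IP\times_P\mathrm{Bl}_JP\to\mathrm{Bl}_IP$ is dominated by a tower.*

*Proof.* Put $Y=\mathrm{Bl}_IP$. We will multiply $I$ by further elements of $\mathcal I(\Psi)$ finitely many times. A *monomial* is a quotient of two ideals of $\mathcal I(\Psi)$ which have become invertible on $Y$. After such a change of $I$, any given finite set of monomials is locally totally ordered by inclusion, so their sums and intersections are monomials.

*Step 1: dividing $\varphi$ by a monomial.* Let $\mathfrak c$ be generated by $\pi^{c_\varphi}$ and the coefficients of $\varphi$. For each expansion (1) of $\varphi$ with $Q\in\Psi$, put $M=e_\rho^{-1}\sum_ke_{f_k}e_Q^k$. Define the monomial
$$m=(\pi^{c_\varphi})+\Big(\mathfrak c\cap\bigcap M\Big).$$

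We claim that $\varphi\in m$. Clearly $\varphi\in\mathfrak c$, so consider a point where some $M$ is a proper ideal. There $e_\rho$ is not generated by $\pi^{c_\rho}$, because $\pi^{c_\rho}\in e_{f_0}$. So it is generated by $\rho$, and (1) gives $\varphi\in M$. This proves the claim.

Write $\varphi=m\varphi'$, where $\varphi'$ is a section of a line bundle on $Y$. The ideal $J$ is a polynomial in $e_\varphi=m\varphi'+(\pi^{c_\varphi})$ with coefficients in $\mathcal I(\Psi)\cup\{0\}$. Hence
$$J\mathcal O_Y=(\mu_0,\ \mu_1\varphi',\ \dots,\ \mu_n\varphi'^{\,n})$$
with effective monomials $\mu_k$. Moreover, $\mu_0$ divides every $\mu_k$ at the points where $m=(\pi^{c_\varphi})$.

*Step 2: the tower.* Let $A=\mathbb A^{n+1}_{\mathbb Z}$ have coordinates $\mu_0,\dots,\mu_n$, and let $x$ be a coordinate on $\mathbb A^1$. Consider the toric blow-up of $A\times\mathbb A^1$ in the ideal $(\mu_kx^k)_k$.

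Choose a smooth monomial blow-up $A'\to A$ such that the normalized strict transform $\mathcal X$ is equidimensional over $A'$. This is done by subdividing the fan of $A$ along the images of all cones; cf. [AK, §4]. Since $\mathcal X$ is Cohen–Macaulay, it is flat over $A'$. Next choose a sequence of blow-ups of intersections of two invariant divisors of $A'\times\mathbb A^1$ whose result maps to $\mathcal X$ [DP, II]. Each of these blow-ups is the zero scheme of a linear form in a $\mathbb P^1$-bundle.

The line bundles with sections $\mu_k,\varphi'$ map $Y$ to the quotient of $A\times\mathbb A^1$ by its torus. After a change of $I$, this map lifts to the quotient of $A'\times\mathbb A^1$. Pulling back the sequence of blow-ups, we get a tower $T\to Y$. It has a morphism to the projective bundle in which $\mathrm{Bl}_JY$ is embedded by the generators $\mu_k\varphi'^{\,k}$. As $T$ is reduced, it suffices to show that each point $\tau\in T$ maps into $\mathrm{Bl}_JY$. This is clear if $\pi(\tau)\neq0$.

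Suppose $\pi(\tau)=0$. Let $z\in Y$ be the image of $\tau$, and let $t$ be an $\Omega$-point of $Y$ centred at $z$ whose residue field contains that of $\tau$. Trivialize all line bundles near $z$. Since $\mathcal X\times_{A'}\operatorname{Spec}\Omega^\circ$ is flat over $\Omega^\circ$, the image of $\tau$ in it lifts to an $\Omega^\circ$-point. So there is $y\in\Omega^\circ$, reducing to $\varphi'(z)$, such that the image of $\tau$ in $\mathbb P^n$ is the reduction of $(\mu_k(t)y^k)_k$.

We will find an $\Omega$-point $t'$ with the same reduction as $t$, for which $(\mu_k\varphi'^{\,k})(t')$ has this reduction too. This suffices, because $t'$ lifts to $\mathrm{Bl}_JY$. If $|y|=1$ or $|m|=|\pi|^{c_\varphi}$ at $t$, take $t'=t$. From now on assume that $|y|<1$ and $|m|>|\pi|^{c_\varphi}$.

*Step 3: moving $t$ in a disc.* Choose a pair $(T_0,T_1)$ suited to $z$. Let $t_\varepsilon$ be the point of $P$ obtained from $t$ by adding $\varepsilon$ to the coordinate $T_1/T_0$. Write $\psi(t_\varepsilon)=\sum\psi_i\varepsilon^i$ for a form $\psi$, and put $\|\psi\|_r=\max|\psi_i|r^i$. The numbers $|e_\psi|$, $|m|$, $|M|$ below are taken at $t$.

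Let $r\le1$ be the largest number such that
$$|\psi_i|\,r^i\le|e_\psi|\qquad\text{for all }\psi\in\Psi,\ i\ge1. \tag{2}$$
For $|\varepsilon|<r$ we have $|\psi(t_\varepsilon)-\psi(t)|<|e_\psi|$. Hence $t_\varepsilon$ lifts to $Y$ with the same reduction as $t$. The values of local equations of monomials at $t_\varepsilon$ and at $t$ differ by factors with residue $1$.

We claim that $\|\varphi\|_r\ge|m|$. If $r=1$, this follows from $|\pi|^{c_\varphi}<|m|\le|\mathfrak c|$.

If $r<1$, take $Q\in\Psi$ of least degree for which equality occurs in (2). Then $\|Q\|_r=|e_Q|$, and the normalized reduction of $Q$ on the closed disc of radius $r$ is non-constant. By $(*)$, some expansion (1) for this $Q$ and our pair has $|\rho|\ge|\pi|^b$. For this expansion $|e_\rho|=|\rho|$ and $|M|\geq|m|>|\pi|^{c_\varphi}$.

Let $k$ be an index with $|e_{f_k}||e_Q|^k=|\rho||M|$. Then $|e_{f_k}|>|\pi|^{b+c_\varphi}$, and therefore $|f_k(t)|=|e_{f_k}|$. Since $\deg f_k<\deg Q$, the inequalities (2) for $f_k$ are strict. So $f_k$ has constant non-zero normalized reduction on the closed disc. The same holds for $\lambda$. The remaining terms of (1) have norm $<|\rho||M|$.

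Thus the right-hand side of (1), divided by an element of absolute value $|\rho||M|$, reduces to a non-zero polynomial with constant coefficients in the reduction of $Q$. It follows that $\|\varphi\|_r=|M|\geq|m|$, as claimed.

Both $\varphi(t)$ and $m(t)y$ have absolute value $<|m|$. So the polynomial $\varphi(t_\varepsilon)-m(t)y$ has a constant term smaller than its $r$-norm, and hence a root with $|\varepsilon|<r$. Take $t'=t_\varepsilon$. ∎

## §4. Three lemmas on torsors

We recall a compactification theorem. An isotrivial reductive group scheme $G$ has a smooth projective $G\times G$-equivariant compactification in which it is fibrewise dense [Na], [Li]. For adjoint groups one can take the wonderful compactification [DP]. Over a normal affine base, twisting then embeds any $G$-torsor $E$ as a fibrewise dense open subscheme of a smooth projective scheme $\bar E$.

**4.1. Lemma.** *Let $B$ be a smooth variety. Let $g:D\to B$ be a $\mathbb P^1$-bundle, or the blow-up of a smooth subvariety of codimension two. Let $G$ be a reductive $B$-group and $F$ a $G$-torsor over $D$. The points of $B$ over which $F$ is trivial on the geometric fibre form an open set. Over this set, $F$ is pulled back from the base.*

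*Proof.* Pass to the completed strict henselization at such a point, with maximal ideal $\mathfrak n$. The sheaves $\mathfrak n^i\mathcal O_D/\mathfrak n^{i+1}\mathcal O_D$ are globally generated on a line or a point, so they have no $H^1$. Therefore the trivialization lifts formally, and it algebraizes. Since $g_*\mathcal O_D=\mathcal O_B$, flat descent shows that $\operatorname{Spec}g_*\mathcal O_F$ is a $G$-torsor over the local ring, with pullback $F$. This spreads out to a neighbourhood. ∎

We also use the following standard patching. Let $C\to\mathbb A^1_B$ be étale along a closed subscheme $Z$ which is finite over $B$, and assume that it embeds $Z$. After shrinking $C$ around $Z$, the subscheme $Z$ is the full preimage of its image. A torsor on $C$ which is trivialized off $Z$ then glues with the trivial torsor to a torsor on $\mathbb P^1_B$.

**4.2. Lemma (Moving Lemma).** *Let $X$ be a smooth quasi-projective scheme over a field, $G$ a reductive $X$-group and $E$ a generically trivial $G$-torsor. Then $E$ is trivial over an open subscheme of some $\mathbb A^N_X$ which is dense in every fibre.*

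*Proof.* We may replace the base by a fibrewise dense open subscheme of an affine space over it. If sections $a_i$ of an ample bundle have affine non-vanishing loci which cover the base, then $\{\sum a_iu_i\ne0\}$ is such a subscheme and is affine. So we may keep the base affine. In particular, assume $X$ is affine and connected, of dimension $d>0$.

We start with $B=X$ and change $B$ in this way several times. This allows us to make *general choices*. These are choices parametrized by an affine space over $B$, subject to an open condition which can be met over each geometric point of $B$.

*A curve.* Let $E$ be trivial off a proper closed subset $Z_0\subset X$. Intersect $X_B$ with $d-1$ general quadrics through the tautological $B$-point $\Delta$. They miss the points of the closure of $Z_0$ at infinity, and by Bertini's theorem the intersection is a smooth curve along $Z_0$ and $\Delta$. After shrinking we obtain a smooth quasi-affine $B$-curve $C\to X$ with a section $\Delta$. There is a closed $B$-finite $Z\supset\Delta$ off which the pullback $\mathcal E$ of $E$ is trivial, and $\Delta^*\mathcal E=E_B$.

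*Equating the groups.* Let $\mathcal G$ be the pullback of $G$ along $C\to X$. It agrees with $G_B\times_BC$ along $\Delta$. After a finite étale cover of $C$ to which $\Delta$ lifts, the two groups have the same outer class. Their isomorphisms in this class form a torsor $I$ under an adjoint group, with a section along $\Delta$.

Intersect $\bar I$ with general hypersurfaces of high degree through this section. By Bertini's theorem we obtain a scheme which, over a neighbourhood of $Z$, is finite étale and contained in $I$. Replacing $C$ by it, we may assume $\mathcal G=G_B\times_BC$, compatibly with $\Delta$.

A general function $C\to\mathbb A^1_B$ is étale along $Z$ and embeds $Z$. Patching gives a $G_B$-torsor $F$ on $\mathbb P^1_B$ which is trivial off a finite $Z\subset\mathbb A^1_B$, with $0\in Z$ and $F|_0=E_B$. Pull it back along $t\mapsto t^n$, where $n$ is the order of $\pi_1(G^{\rm ad})$. Then $F^{\rm ad}$ has trivial topological type on every geometric fibre.

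*Trivializing the fibres.* A general complete intersection in the scheme of Borel subgroups is a finite étale cover $Y$ of $B$. The group $G_Y$ has a pair of opposite Borel subgroups. Their unipotent radicals $U^\pm$ are isomorphic, as schemes, to vector bundles. Embed $Y$ in $\mathbb A^1_B\setminus Z$ by a general function. The formal neighbourhood of $Y$ is then $\mathcal O(Y)[[y]]$.

Modify $F$ along $Y$ by a loop which is an alternating product of $2j$ points of $U^+$ and $U^-$, whose coordinates are Laurent polynomials in $y$ with exponents in $[-j,j]$. These loops are parametrized by a vector bundle over $B$.

Over an algebraically closed field $\kappa$, the groups $U^\pm(\kappa((y)))$ generate $G^{\rm sc}(\kappa((y)))$. The latter acts transitively on each component of the affine Grassmannian of $G^{\rm ad}$. So on any given geometric fibre one of our loops, for large $j$, makes $F^{\rm ad}$ trivial. This is an open condition by Lemma 4.1, so by quasi-compactness one $j$ works for all fibres.

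Choose a general loop. By Lemma 4.1, the new torsor $F^{\rm ad}$ is pulled back from $B$. It is trivial at $\infty$, hence trivial. So $F$ comes from a torsor under the centre $Z(G)$. Since
$$H^1(\mathbb P^1_B,Z(G))=H^1(B,Z(G))\oplus\operatorname{Hom}(\mathbb G_m,Z(G)),$$
with the second summand induced by $\mathcal O(1)$, the fibres of $F$ at $0$ and $\infty$ are isomorphic. Thus $E_B$ is trivial. ∎

**4.3. Lemma.** *Let $A$ be a local ring and $G$ a reductive $A$-group. A $G$-torsor $E$ over $A$ which is trivial over a fibrewise dense open subscheme of $\mathbb A^N_A$ is trivial.*

*Proof.* If the residue field is infinite, the open subscheme has an $A$-point. Suppose it is finite. The previous case applies to $A[t]$ localized at the generic point of the closed fibre. So $E$ is trivial off an $A$-finite closed subscheme $Z\subset\mathbb P^1_A$, and we may assume $0\in Z$.

Over the semilocal ring of $Z$ in $\mathbb P^1_A$ choose a monic polynomial of large degree $n$ with two properties. Along the section $0$ it is the product of the variable and a polynomial with irreducible reduction. At the other closed points it is irreducible. It defines an étale curve $C\to\mathbb P^1_A$ with a section over $0$. The preimage $Z'$ of $Z$ is finite. It has one rational closed point and a bounded number of other closed points, all of degree $\ge n-1$.

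For large $n$ the Chinese remainder theorem gives a function near $Z'$ which is étale along $Z'$ and embeds it in $\mathbb A^1_A$. Patching gives a torsor on $\mathbb P^1_A$ which is $E$ along one section and trivial along another. Over a semilocal ring, the restrictions of a reductive torsor on $\mathbb P^1$ to any two sections are isomorphic [ČF, Theorem 3.5]. ∎

## §5. A Descent Lemma

Let $S$ be a smooth affine $\mathbb F_p$-scheme, $G$ a reductive $S$-group and $E$ a $G$-torsor. In this section $T,T',U$ are reduced quasi-projective $S$-schemes.

**5.1. Definition.** A *chart* is a smooth quasi-projective $S$-scheme over which $E$ is generically trivial. We call $U$ *charted* if it has an $S$-morphism to a chart, after its structure map has been composed with a power of $\mathrm{Fr}_S$.

An open subscheme of $\mathbb A^N_T$ is *$m$-large* if its complement has codimension $>m$ in every fibre. We call $T$ *good* if, for every $m$, some $\mathbb A^N_T$ has an $m$-large charted open subscheme.

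**5.2. Theorem (Descent Lemma).** *Let $T'\to T$ be a step. If $T'$ is good, then so is $T$.*

*Proof.* Fix $m$. We look for an $m$-large charted open subscheme over $T$. We are free to replace $T$ by an $m$-large open subscheme of an affine space over it, and to twist its structure map by Frobenius.

The complement of an $(m+1)$-large open subscheme of $\mathbb A^N_{T'}$ has closed image in $\mathbb A^N_T$, of fibrewise codimension $>m$. So we may assume that there is an $S$-morphism $\sigma$ from $T'$ to a chart $X$.

Let $T'$ be given by $(V,\ell)$, and put $P_T=\mathbb P(V)$. A twist of $V$ by a power of an ample bundle is globally generated. Hence $T$ has an immersion into a smooth quasi-projective $S$-scheme $B$ such that $(V,\ell)$ is induced from $B$. We take for $B$ the total space of a rank two bundle over the product of a Grassmannian and a projective space, with $\ell$ the tautological section. Let $P\to B$ be the corresponding $\mathbb P^1$-bundle. Then $D=\{\ell=0\}\subset P$ is the blow-up of $B$ along the zero section.

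*Step 1: extending $\sigma$ to $P_T$.* A power of Frobenius of the scheme $T''=\{\ell^2=0\}\subset P_T$ factors through $T'$. After twisting we may therefore assume that $\sigma$ is defined on $T''$.

Embed $X$ in a projective space over $S$, and let $\sigma_i$ be the coordinates of $\sigma$. Let $\mathcal A$ be ample on $P_T$. Clearing denominators on an affine cover, we find $k$ and generating sections $g_j$ of $\mathcal A^k\otimes\sigma^*\mathcal O(-1)$ on $T''$ such that all the $g_j\sigma_i$ extend to $P_T$. Replace $X$ by its product with a projective space, $\sigma$ by $(\sigma,g)$, and use the Segre embedding. Adjoin further coordinates which vanish exactly on $T''$. Then $\sigma$ is the restriction of an $S$-morphism $\tilde\sigma:P_T\to\mathbb P^a_S\supset X$.

Let $\bar X$ be the closure of $X$. In the blow-up of $\mathbb P^a_S\times_SP$ along $\bar X\times_SD$, take the open subscheme on which $\ell$ generates the exceptional ideal. Remove from it the preimage of $(\bar X\setminus X)\times_SD$, and call the result $N_0$.

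If $X$ is locally given by $\gamma_i=0$, where the $\gamma_i$ are part of a system of étale coordinates, then $N_0$ is given by $\gamma_i=\ell v_i$ with new variables $v_i$. So $N_0$ is smooth over $P$, and its restriction to $D$ maps to $X$.

Locally $\tilde\sigma^*\gamma_i=\ell^2\gamma_i'$, and putting $v_i=\ell\gamma_i'$ lifts $\tilde\sigma$ to a $P$-morphism $P_T\to N_0$. This does not depend on the choices, as one checks on each irreducible component of the reduced scheme $P_T$. If $\ell$ is not identically zero on the component, the lifting is unique. Otherwise it is the zero section of the normal bundle.

*Step 2: moving the poles.* By Lemma 4.2, $E$ is trivial on a fibrewise dense open $\Theta\subset\mathbb A^N_X$. Let $\mathcal N$ be a sufficiently ample bundle on $P$. Let $N_1\to N_0$ be the total space of $\mathcal N^{\oplus(N+1)}$, with coordinates $u_0,\dots,u_N$. Let $\Sigma\subset N_1$ be the closed set of points over $D$ at which $u_0=0$, or at which the induced point $(x,u_i/u_0)$ of $\mathbb A^N_X$ is outside $\Theta$.

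Take for $u$ the universal member of a finite-dimensional space of sections on $P_T$ whose values at any $m+1$ points of a geometric fibre are independent. The condition that a whole fibre of $P_T$ maps into $\Sigma$ is closed. It has codimension $>m$ among the parameters over each point of $T$. So we may assume that we have a $P$-morphism $P_T\to N_1$ which sends no fibre, and no generic point of $T'$, into $\Sigma$.

Let $h_1,\dots,h_r$ be sections of a line bundle $\mathcal H$ on $N_1$ with common zero set $\Sigma$. Let $\mathcal M$ be sufficiently ample on $P$, and let $N_2\to N_1$ be the total space of $(\mathcal M\otimes\mathcal H^{-1})^{\oplus r}$, with coordinates $w_i$. Put
$$h=\sum h_iw_i\in H^0(N_2,\mathcal M).$$

Choose $w$ universally in the same way as $u$. We obtain a $P$-morphism $\phi_T:P_T\to N_2$ such that $q_T=\phi_T^*h$ vanishes identically on no fibre of $P_T$ and on no component of $T'$. By construction $E$ has a section $s$ over $N_{2,D}\setminus\{h=0\}$.

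*Step 3: the scheme of germs.* For $n\ge2$ let $X_n$ be the $B$-scheme of pairs $(q,\phi)$ of the following kind. The section $q$ of $\mathcal M$ on $P$ is fibrewise non-zero, and $\phi:\{q^n=0\}\to N_2$ is a $P$-morphism with $\phi^*h\equiv q \bmod q^n$. This is a closed subscheme of a Weil restriction along a finite flat map, so it is quasi-projective. The pair $(q_T,\phi_T)$ gives a $B$-morphism $T\to X_n$.

We show that $X_n$ is smooth over $B$. Let $\Lambda\to\Lambda_0$ be a surjection of artinian local rings with algebraically closed residue field. Suppose we are given a $\Lambda$-point of $B$ and a pair $(q,\phi)$ over $\Lambda_0$.

Since $N_2\to P$ is smooth, $\phi$ extends to a map $\tilde\phi$ on the completion of $P_\Lambda$ along $\{q=0\}$. By Weierstrass preparation $\tilde\phi^*h=\tilde q\,v$, where $\tilde q$ is a global section lifting $q$ and $v$ is a unit. Over $\Lambda_0$ we have $v\equiv1\bmod q^{n-1}$. Choose a unit $v_1\equiv1\bmod\tilde q^{\,n-1}$ which agrees with $v$ over $\Lambda_0$, and multiply the coordinates $w_i$ of $\tilde\phi$ by $v_1/v$. As $h$ is linear in $w$, this gives the required lifting.

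Discard the components of $X_n$ which do not meet the image of $T$. The scheme $D_n=D\times_BX_n$ is the blow-up of $X_n$ along a smooth centre of codimension two. The section $q$ is not a zero divisor on $D_n$, because it is generically non-zero on $T'$.

*Step 4: modifying the torsor.* Embed $G$ in a general linear group. Then $s$ becomes an isomorphism of vector bundles off $\{h=0\}$, and for some $c\geq 1$ both $h^cs$ and $h^cs^{-1}$ are regular. Take $n=2c$.

Consider a $D_n$-scheme on which $q$ is not a zero divisor. Let $\phi_1,\phi_2$ be two $D$-morphisms from it to $N_{2,D}$, defined near $\{q=0\}$, which agree with $\phi$ modulo $q^n$. Each $\phi_i^*h$ is a unit multiple of $q$ near $\{q=0\}$, and
$$(h^cs^{-1})(\phi_1)\cdot(h^cs)(\phi_2)\equiv(\phi_1^*h)^{2c}\equiv0\pmod{q^{n}}.$$
Hence $s(\phi_1)^{-1}s(\phi_2)$ is regular. So is its inverse, by symmetry, and it is therefore a section of $G$.

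Étale locally on $D_n$ such liftings $\phi_1$ exist, by smoothness. We thus obtain a well-defined $G$-torsor $F$ on $D_n$. It equals $E$ off $\{q=0\}$, and near $\{q=0\}$ it is trivialized by the sections $s(\phi_1)$. Its pullback to $T'$ is trivialized globally by $s(\phi_T)$.

By Lemma 4.1 there is an open subscheme $X_n^\circ$, containing the image of $T$, over which $F$ is the pullback of a $G$-torsor $X'\to X_n^\circ$. This torsor is generically isomorphic to $E$. So its total space $X'$ is a chart.

The trivialization of $F$ on $T'$ lifts $T'\to X_n^\circ$ to $X'$. Since $X'$ is affine over $X_n^\circ$, the lifting factors through the Stein factorization of $T'\to T$. That is a finite universal homeomorphism onto $T$, because the geometric fibres of $T'\to T$ are connected. A power of $\mathrm{Fr}_T$ factors through it. Hence $T$ is charted. ∎

## §6. Geometric case of the Frobenius Theorem

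**6.1. Theorem.** *Theorem 1.2 holds when $R$ is flat and essentially of finite type over $\mathbb Z_{(p)}$.*

*Proof.* Spread $R$, $G$ and $E$ out to an integral regular affine scheme $X$ of finite type over $\mathbb Z_{(p)}$. Choose a closed point $x$ in the closure of the point defined by $R$. It suffices to treat $\mathcal O_{X,x}$, and we may shrink $X$ around $x$.

*A presentation.* Let $x_1,\dots,x_d$ be regular parameters at $x$. The residue field is finite, so they define a map $X\to\mathbb A^d_{\mathbb Z_{(p)}}$ which is unramified at $x$. Hence $X$ is locally closed in an étale $\mathbb A^d_{\mathbb Z_{(p)}}$-scheme $Y=\operatorname{Spec}B$. Comparing dimensions, we find that near $x$ it is defined by one equation
$$F=p-f,\qquad f\in(x_1,\dots,x_d)B .$$

The pair $(G,E)$ is given by a torsor under the smooth affine group $H$ of §1. So it extends to $Y$, after $Y$ is replaced by an étale neighbourhood of $x$. We may assume that $G$ is isotrivial on $Y$. Let $\bar E\to Y$ be a smooth projective compactification of $E$ as in §4.

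Put $B_0=B/pB$ and $S=\operatorname{Spec}B_0$. We may assume that $S$ is irreducible. Then $f\ne0$ in $B_0$, and $X_{\mathbb F_p}=\{f=0\}\subset S$. The scheme $\bar E_S$ is a chart in the sense of §5, since $E$ is trivial over itself.

*The generic fibre.* A rational section of $E_X$ becomes a morphism to $\bar E$ on some blow-up of the smooth affine variety $X_{\mathbb Q}$. By Corollary 2.3, $\bar E_{X_{\mathbb Q}}\to X_{\mathbb Q}$ is dominated by a tower. By Corollary 2.4 there is a $p$-admissible blow-up $X^+\to X$ and a tower over $X^+_{\mathbb F_p}$ whose top has an $S$-morphism to $\bar E_S$.

*Tilting.* We claim that there are a power $q$ of $p$ and an $f$-admissible blow-up $S^+$ of $S_q=\operatorname{Spec}B_0^{1/q}$ with an $S$-morphism
$$\{f=0\}_{S^+}\longrightarrow X^+_{\mathbb F_p}. \tag{3}$$

Since $B$ is étale over $\mathbb Z_{(p)}[x_1,\dots,x_d]$, the $p$-adic completion of $B[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]$ is the ring of Witt vectors $W(B_0^{\rm perf})$. Write $F=[F_0]+p[F_1]+\cdots$ in this ring. Then $F_0=-f$. At the point $x$ the element $F$ specializes to $p$, so $F_1(x)\ne0$. After shrinking, $F_1$ is a unit.

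Let $C$ be the $f$-adic completion of $B_0^{\rm perf}$. Then $F$ is primitive of degree one in $W(C)$. So $C^\sharp=W(C)/F$ is a perfectoid $B/F$-algebra with tilt $C$, and $C^\sharp/p=C/f$.

By [Sch, Theorem 6.3] and [KL, §3.6], the adic spaces $\operatorname{Spa}(C^\sharp[1/p],C^\sharp)$ and $\operatorname{Spa}(C[1/f],C)$ have the same underlying space $\mathcal U$. Moreover, there is an isomorphism of sheaves of $B_0/f$-algebras
$$\mathcal O^{\sharp+}/p\simeq\mathcal O^+/f .$$
The ideal defining $X^+$ contains a power of $p$, so it becomes invertible in $\mathcal O^{\sharp+}$. We obtain a morphism of locally ringed spaces $(\mathcal U,\mathcal O^+/f)\to X^+_{\mathbb F_p}$ over $S$.

On the other hand, $(\mathcal U,\mathcal O^+/f)$ is the inverse limit of the subschemes $\{f=0\}$ in all $f$-admissible blow-ups of all the $S_q$ [FK, II, Appendix A]. As $X^+_{\mathbb F_p}$ is of finite presentation, our morphism factors through one of them. This gives (3).

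*Descent.* The scheme $S_q$ is a smooth irreducible affine variety over $\mathbb F_p$. By Corollary 2.3, $S^+\to S_q$ is dominated by a tower. Restrict this tower to $T_0=\{f=0\}_{\rm red}\subset S_q$. Compose it with the pullback along (3) of the tower over $X^+_{\mathbb F_p}$. The result is a tower over $T_0$ whose top has an $S$-morphism to the chart $\bar E_S$.

The top is therefore good. By the Descent Lemma, applied to each step, $T_0$ is good.

So a fibrewise dense open subscheme of some $\mathbb A^N_{T_0}$ maps to a chart, up to Frobenius. By Lemma 4.2 applied to this chart, a Frobenius pullback of $E$ is trivial on a fibrewise dense open subscheme of some $\mathbb A^{N'}_{T_0}$. By Lemma 4.3 this pullback is trivial over the local ring of $T_0$ at the point above $x$.

Finally, $T_0\to X_{\mathbb F_p}$ is a finite universal homeomorphism, so a power of the Frobenius of $X_{\mathbb F_p}$ factors through it. Thus a Frobenius pullback of $E$ is trivial over $\mathcal O_{X,x}/p$. ∎

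## §7. Proof of the Frobenius Theorem

If $p=0$ in $R$, then $E$ itself is trivial by [FP] and [P2]. Assume $p\neq0$ in $R$.

By Popescu's theorem [Po1], $R$ is a filtered colimit of regular local rings $R_\alpha$ essentially of finite type over $\mathbb Z$. After localizing them we may assume that the maps $R_\alpha\to R$ are local. Then each $R_\alpha$ has residue characteristic $p$ and is flat over $\mathbb Z_{(p)}$.

The torsor $E$ is trivial over $R[1/h]$ for some $h\ne0$. For large $\alpha$, the group $G$, the torsor $E$, the element $h$ and the trivialization all descend to $R_\alpha$. The descended element $h_\alpha$ is non-zero, so the descended torsor $E_\alpha$ is trivial over the field of fractions of $R_\alpha$.

By Theorem 6.1, $(\mathrm{Fr}^n)^*E_\alpha$ is trivial over $R_\alpha/p$ for some $n$. Frobenius commutes with the map $R_\alpha/p\to R/p$. Hence $(\mathrm{Fr}^n)^*E$ is trivial over $R/p$. This proves Theorem 1.2, and with it Theorem 1.1. ∎
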